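\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage{enumerate}
\usepackage[margin=2cm]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{assumption}{Assumption}
\renewcommand{\theassumption}{A\arabic{assumption}}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\X}{\mathsf{X}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\loc}{\mathrm{loc}}

\title{Sharp critical mass for chemotaxis kinetic models without symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
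We establish the Keller-Segel dichotomy at the kinetic level, with the exact threshold and with no symmetry assumption. We consider the planar Othmer-Dunbar-Alt system for a class of turning kernels which leave the density $e^{\chi S}$ invariant, such as $\chi(v\cdot\nabla S)_++\chi(v'\cdot\nabla S)_-$. Every solution of mass $M\le 8\pi/\chi$ is global. Every solution with $8\pi/\chi<M<16\pi/\chi$ forms a Dirac mass in finite time. For larger masses every solution blows up in finite or infinite time, and we give a criterion for the time to be finite. The threshold coincides with that of the drift-diffusion limit. The virial identity does not close without symmetry. We use it instead to show that a concentrated excess of mass must dissipate free energy at a definite rate.
\end{abstract}

\section{Introduction}

We determine the mass which separates global existence from blow-up for a class of kinetic models of chemotaxis in the plane. These models are of Othmer-Dunbar-Alt type \cite{ODA}:
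\begin{equation}\label{model}
\left\{\begin{array}{l}
\displaystyle \partial_tf+v\cdot\nabla_xf=\int_V\big(T(\nabla S,v,v')f'-T(\nabla S,v',v)f\big)\,dv'\,,\quad x\in\RR^2\,,\ t>0\,,\medskip\\
\displaystyle -\Delta S=\rho=\int_Vf\,dv\,,\qquad\text{in the sense that}\quad\nabla S=-\frac{x}{2\pi|x|^2}*\rho\,.
\end{array}\right.
\end{equation}
Here $f=f(t,x,v)$ is the density of cells, $f'=f(t,x,v')$, and $S$ is the chemoattractant. The velocity set $V$ is the unit disc, and \emph{$dv$ is normalized to be a probability measure}. The turning kernel $T$ is the rate of the jumps $v'\to v$. The main example is
\begin{equation}\label{example}
T(\nabla S,v,v')=\sigma+\chi\,(v\cdot\nabla S)_++\chi\,(v'\cdot\nabla S)_-\,,\qquad\sigma\ge0\,,\quad\chi>0\,,
\end{equation}
where $s_\pm=\max(\pm s,0)$. Cells prefer new directions which point up the gradient, and they turn more often when they move down the gradient.

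Bournaveas and Calvez \cite{BC} discovered a critical mass phenomenon for \eqref{model} with the kernel $\chi(v\cdot\nabla S)_+$. They proved that spherically symmetric solutions are global for small mass and blow up for large mass. Their two thresholds differ by a factor of about $40$, and both proofs depend on the symmetry. We show that for kernels such as \eqref{example} the gap can be closed and the symmetry removed.

\subsection{Main results (blow-up and global existence)}

\begin{assumption}[Initial datum]\label{A1}
The function $f_0\ge0$ lies in $L^1\cap L^\infty(\RR^2\times V)$, and $\iint\log(1+|x|)f_0<\infty$. Its mass is denoted by $M$.
\end{assumption}

\begin{assumption}[Turning kernel]\label{A2}
There are $C_0\ge1$ and $c_0,\chi>0$ such that, for all $p,\tilde p\in\RR^2$ and $h\in L^2(V)$,
\begin{gather}
0\le T(p,v,v')\le C_0(1+|p|)\,,\qquad|T(p,v,v')-T(\tilde p,v,v')|\le C_0|p-\tilde p|\,,\label{K1}\\
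\int_V\big(T(p,v,v')-T(p,v',v)\big)\,dv'=\chi\,p\cdot v\,,\label{K2}\\
\iint T(p,v,v')\,(h-h')^2\,dvdv'\ge c_0|p|\iint(h-h')^2\,dvdv'\,.\label{K3}
\end{gather}
\end{assumption}

The balance condition \eqref{K2} says that $e^{\chi S}$ is a steady state when $S$ is frozen. It makes the free energy
\[
\cF(f)=\iint f\log f\,dvdx+\frac{\chi}{4\pi}\iint\log|x-y|\,\rho(x)\rho(y)\,dxdy
\]
nonincreasing. We denote by $[0,t^*)$ the maximal interval of existence of the solution in $L^1\cap L^\infty$.

\begin{definition}[Blow-up]
A solution blows up if $\sup_{t<t^*}\|\rho(t)\|_{L^p}=\infty$ for every $p>1$. It blows up in finite time if moreover $t^*<\infty$.
\end{definition}

\begin{theorem}[Blow-up above the critical mass]\label{thm:BU}
Assume \ref{A1}, \ref{A2} and $\chi M>8\pi$. Then the solution of \eqref{model} blows up. It blows up in finite time in each of the following cases:
\begin{enumerate}[(a)]
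\item $\chi M<16\pi$;
\item $\chi\sup_x\int_{B(x,2)}\rho_0\le16\pi-\eta_0$ for some $\eta_0>0$, and $\cF(f_0)\le-C$, where $C$ depends only on $M,\eta_0,\chi,C_0,c_0$.
\end{enumerate}
\end{theorem}

\begin{theorem}[Collapse, and global existence up to the critical mass]\label{thm:GE}
Assume \ref{A1} and \ref{A2}. If $t^*<\infty$, then $\rho(t)$ converges narrowly as $t\to t^*$ to a measure which has an atom of mass $m^*$ with $8\pi/\chi\le m^*<M$. In particular the solution is global if $\chi M\le8\pi$.
\end{theorem}

\begin{corollary}[Sharp threshold]
Assume \ref{A1}, \ref{A2} and $\chi M<16\pi$. The solution is global if and only if $\chi M\le8\pi$.
\end{corollary}

We add some comments on the scope of these statements.
\begin{enumerate}[(i)]
\item The kernel \eqref{example} satisfies \ref{A2}. Condition \eqref{K2} follows from $s_+-s_-=s$. For \eqref{K3}, symmetrize $T$ in $(v,v')$ and note that $\int(h-h')^2dv'\ge\frac12\iint(h-h')^2$ for every $v$.
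\item The kernel $\sigma+\chi((v-v')\cdot\nabla S)_+$ also satisfies \ref{A2}. To get \eqref{K3}, compare $h$ and $h'$ with $h(v'')$, and average over those $v''$ for which both $|(v-v'')\cdot p|$ and $|(v'-v'')\cdot p|$ exceed $|p|/10$. They fill more than half of $V$.
\item Data as in (b) exist for every $M>8\pi/\chi$. It suffices to concentrate a lump of any shape, with mass slightly above $8\pi/\chi$, and to spread out the rest.
\item We do not prove that \emph{all} solutions with $\chi M\ge16\pi$ blow up in finite time. Our argument does not exclude two aggregates of critical mass which merge in infinite time.
\item The kernel $\chi(v\cdot\nabla S)_+$ of \cite{BC} does not satisfy \eqref{K2}, and the two theorems do not cover it. Proposition \ref{prop:reg} does cover it, and gives global existence for small mass without symmetry.
\end{enumerate}

The obstacle to blow-up is a friction term in the virial identity, of the type $\int|\nabla S|\,x\cdot j$, where $j=\int vf\,dv$. In \cite{BC} spherical symmetry turns this term into a time derivative. In general it has no sign. It can be bounded by the dissipation of $\cF$, but this bound degenerates when a very thin aggregate is present. We show that if the dissipation is small, then a thin aggregate is close to a steady state of mass $8\pi/\chi$, hardly moves, and stays thin. It then draws in the mass around it. Thus a concentrated excess of mass either dissipates free energy or moves to a much smaller scale. A covering argument in time turns this alternative into a bound on $t^*$.

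Section \ref{sec:prelim} contains the local theory and the a priori estimates. Theorem \ref{thm:BU} is proved in Section \ref{sec:BU}, and Theorem \ref{thm:GE} in Section \ref{sec:GE}. Appendix \ref{app:A} describes solutions with small dissipation, and Appendix \ref{app:B} proves a lower bound for the free energy.

\subsection{Brief review of earlier work}

Global existence for arbitrary mass is known when the kernel is delocalized or grows subcritically in $\nabla S$ \cite{CMPS,BCGP,BC08}. The growth \eqref{K1} is critical for these methods. In \cite{BC} a proof of global existence by an endpoint Strichartz estimate was suggested, but the endpoint estimate for free transport was later shown to fail \cite{BBGL}. Carrillo and Yan \cite{CY} explored numerically, for radial data, the gap between the thresholds of \cite{BC}. Nouri and Schmeiser \cite{NS} found a critical mass for a different model, in which the moment equations close. We are not aware of a published proof of finite-time blow-up for \eqref{model} without spherical symmetry.

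Condition \eqref{K2} is not new. For a given potential it is the invariance condition of velocity-jump samplers, see Monmarch\'e, Rousset and Zitt \cite{MRZ}. The kernel \eqref{example} is the local version of a kernel in \cite{CMPS}, with equal weights on the new and the old direction. The functional in Lemma \ref{lem:inter} is modelled on those of Bony \cite{Bony} and of the interaction Morawetz estimates \cite{CKSTT}. The idea of deducing finite-time blow-up from a lower bound on the dissipation comes from Winkler's work \cite{Win} on the radial parabolic system.

\subsection{The Keller-Segel system and the drift-diffusion limit (formal)}

Consider $\epsilon\partial_tf+v\cdot\nabla_xf=\epsilon^{-1}(\rho-f)+Qf$, where $Qf$ is the right-hand side of \eqref{model}. By \eqref{K2} we have formally $f=\rho-\epsilon v\cdot(\nabla\rho-\chi\rho\nabla S)+O(\epsilon^2)$. The limit equation is therefore
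\[
\partial_t\rho=\tfrac14\nabla\cdot(\nabla\rho-\chi\rho\nabla S)\,,\qquad-\Delta S=\rho\,.
\]
Its solutions are global for $\chi M\le8\pi$ and blow up for $\chi M>8\pi$ \cite{BDP,BCM}; see \cite{SS} for the formation of Dirac masses. For fixed $\epsilon$ the scaled equation is, after a change of time, system \eqref{model} with the kernel $\epsilon^{-1}+T$. This kernel satisfies \ref{A2} with the same $\chi$. Hence the kinetic and the parabolic critical masses are equal for every $\epsilon>0$.

\section{Preliminaries: local existence and a priori estimates}\label{sec:prelim}

Replacing $f$ by $\chi f$, we assume $\chi=1$. We write
\[
E=\nabla S\,,\qquad\X=\partial_t+v\cdot\nabla_x\,,\qquad m(t,x,r)=\int_{B(x,r)}\rho(t,y)\,dy\,.
\]
Unless stated otherwise, constants $C$ depend only on $M,C_0,c_0$.

\subsection{Local existence and the concentration radius}

Since $\|E\|_\infty\le C\|\rho\|_1^{1/2}\|\rho\|_\infty^{1/2}$, the operator $Q$ is locally Lipschitz on $L^1\cap L^\infty$. The fixed-point argument of \cite[Section 2]{BC} gives a unique maximal solution. It is nonnegative and has constant mass. It is absolutely continuous along almost every characteristic, which justifies the chain rule and the use of Lipschitz test functions below. If $\rho$ is bounded on $[0,t^*)$, then $f$ grows at most linearly, and so $t^*=\infty$.

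From $\partial_t\rho+\nabla\cdot j=0$ and $|j|\le\rho$ we see that the logarithmic moment grows at most linearly, and that
\begin{equation}\label{speed}
m(s,x,r)\le m\big(t,y,r+|x-y|+|t-s|\big)\,.
\end{equation}
Set $m_0=1/(32\pi C_0)$.

\begin{proposition}[Regularity criterion]\label{prop:reg}
Assume only \ref{A1} and \eqref{K1}. If for some $r>0$ we have $m(t,x,r)\le m_0$ for all $x$ and all $t<t^*$, then $t^*=\infty$ and $\rho$ is bounded uniformly in time. This holds in particular if $M\le m_0$.
\end{proposition}

\begin{proof}
Fix $t_1<t^*$ and let $N=\sup_{t\le t_1}\|\rho(t)\|_\infty$. Then
\[
J:=\int_0^\infty\sup_{t\le t_1,\,x}m(t,x,s)\,\frac{ds}{s^2}\le\int_0^r\min\Big(\pi N,\frac{m_0}{s^2}\Big)ds+\frac Mr\le2\sqrt{\pi m_0N}+\frac Mr\,.
\]
We have $|E|\le J$ and $\int_V\rho(t-s,x-sv)\,dv=m(t-s,x,s)/(\pi s^2)$. Dropping the loss term in Duhamel's formula, we get
\[
N\le\|f_0\|_\infty+C_0(1+J)J\le\|f_0\|_\infty+C_0\big(1+4M^2/r^2\big)+N/2\,.\qedhere
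\]
\end{proof}

From now on $M>m_0$. We define the \emph{concentration radius}
\[
\ell(t,x)=\inf\{r:\ m(t,x,r)\ge m_0\}\,.
\]
By \eqref{speed} it is $1$-Lipschitz in $t$ and in $x$. It has a positive lower bound on compact subintervals of $[0,t^*)$. By Proposition \ref{prop:reg} and H\"older's inequality, blow-up is equivalent to $\inf\ell=0$, and it occurs whenever $t^*<\infty$.

\subsection{The free energy}

Define
\[
\cD(t,x)=\iint T(E,v,v')\big(\sqrt f-\sqrt{f'}\big)^2dvdv'\,,\qquad D(t)=\int\cD(t,x)\,dx\,.
\]

\begin{lemma}\label{lem:F}
The quantity $\cF(t)=\cF(f(t))$ is finite, and $\cF(t)+\int_s^tD\le\cF(s)$ for $s\le t<t^*$.
\end{lemma}

\begin{proof}
Finiteness follows from the boundedness of $f$ and the logarithmic moment. For $\beta\in C^1([0,\infty))$ with $\beta(0)=0$ we have
\begin{equation}\label{chain}
\int_V\X\beta(f)\,dv=\iint T(E,v,v')\,f'\,\big(\beta'(f)-\beta'(f')\big)\,dvdv'\,.
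\end{equation}
Take $\beta'(s)=1+\log(s+\epsilon)$. The integrand is at most $Tf$. Its limit as $\epsilon\to0$ is
\[
Tf'\log(f/f')\le2T\big(\sqrt{ff'}-f'\big)=T(f-f')-T\big(\sqrt f-\sqrt{f'}\big)^2.
\]
By \eqref{K2}, $\iint T(f-f')=j\cdot E$. By Fatou's lemma the entropy therefore increases by at most $\int_s^t(\int j\cdot E\,dx-D)$. By the continuity equation, the derivative of the second term of $\cF$ is $-\int j\cdot E\,dx$.
\end{proof}

The dissipation measures the distance to a simpler equation. By the Cauchy-Schwarz inequality and \eqref{K3},
\begin{equation}\label{iso}
|E|\Big(\int_V|f-\rho|\,dv\Big)^2\le C\rho\,\cD\,.
\end{equation}
Let $\cR=\int T(E,v,v')(f'-f)\,dv'$ and $\cE=\cR+(v\cdot E)(f-\rho)$. Then \eqref{K2}, \eqref{K1} and \eqref{iso} give
\begin{equation}\label{approx}
\X f=(v\cdot E)f+\cR=(v\cdot E)\rho+\cE\,,\qquad\int_V(|\cR|+|\cE|)\,dv\le C\sqrt{(1+|E|)\rho\,\cD}\,.
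\end{equation}
We also recall the usual symmetrization, valid for a bounded Lipschitz vector field $\Phi$:
\begin{equation}\label{sym}
\int\rho\,E\cdot\Phi\,dx=-\frac1{4\pi}\iint k_\Phi\,\rho(x)\rho(y)\,dxdy\,,\qquad k_\Phi=\frac{(\Phi(x)-\Phi(y))\cdot(x-y)}{|x-y|^2}\,.
\end{equation}

\subsection{An interaction estimate}

\begin{lemma}\label{lem:inter}
For $0<h\le1$ and a compact interval $I\subset[0,t^*)$,
\[
\int_I\int_{\{\ell\ge h\}}(1+|E|)\rho\,dxdt\le C\Big(1+\frac{|I|}h+\int_ID\Big)\,.
\]
\end{lemma}

\begin{proof}
Let $\xi=\min(1,(2\ell/h-1)_+)$ and $Z(t,x,y)=\min\big(\xi(t,x),\xi(t,y),(1-2|x-y|/h)_+\big)$. With $n=(x-y)/|x-y|$, consider
\[
\mathcal M(t)=\iiiint Z\;n\cdot(v-w)\,f(t,x,v)f(t,y,w)\,,\qquad|\mathcal M|\le2M^2\,.
\]
We differentiate in time. The derivatives of $Z$ contribute $O(1/h)$. On the support of $\xi$ we have $m(t,x,h/2)\le m_0$, so the turning terms contribute at most
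\[
4m_0\iint\xi|Qf|\le8C_0m_0\int\xi(1+|E|)\rho=\frac1{4\pi}\int\xi(1+|E|)\rho
\]
in absolute value. The derivative of $n$ contributes
\[
P=\iiiint Z\,\frac{|(v-w)\cdot n^\perp|^2}{|x-y|}f(t,x,v)f(t,y,w)\,.
\]
Let $G=\{x:\int|f-\rho|\,dv\le\rho/32\}$. For $x\in G$ we have $\int|(v-w)\cdot n^\perp|^2f\,dv\ge\rho/4-4\rho/32=\rho/8$. Since $Z\ge\xi(t,x)-2|x-y|/h$, it follows that
\[
P\ge\frac18\int_G\rho\,\Big(2\pi\xi|E|-\frac{2M}h\Big)dx\,.
\]
Outside $G$, \eqref{iso} gives $\rho|E|\le C\cD$. Therefore $(\frac\pi4-\frac1{4\pi})\int\xi\rho|E|\le\mathcal M'+C/h+CD$, and we integrate over $I$.
\end{proof}

\subsection{Concentration with small dissipation}

The next lemma is proved in Appendix \ref{app:A}. It says that a concentration which does not dissipate carries the mass $8\pi$, has height of order $\ell^{-2}$, and does not move.

\begin{lemma}\label{lem:core}
For each $\eta\in(0,1)$ there is $K=K(\eta,M,C_0,c_0)\ge1$ with the following property. Suppose that $l:=\ell(t,x)\le1$, that $J=[t,t+l/4]\subset[0,t^*)$, and that $\int_JD\le1/K$. Then
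\begin{enumerate}[(i)]
\item $m(t,x,Kl)\ge8\pi-\eta$.
\end{enumerate}
If in addition $\ell(t,\cdot)\ge l$ on $B(x,Kl)$, then
\begin{enumerate}[(i)]\setcounter{enumi}{1}
\item for some $s\in J$, the set $\{(y,v):|y-x|<Kl,\ K^{-1}\le l^2f(s,y,v)\le K\}$ has $f(s)$-mass at least $8\pi-\eta$;
\item $\ell(t+l/4,y)>\ell(t+l/4,x)$ whenever $\eta l\le|y-x|\le l/\eta$.
\end{enumerate}
\end{lemma}

\section{Formation of a singularity above the critical mass}\label{sec:BU}

Throughout this section $M>8\pi$, so that $c_M:=M^2/(4\pi)-2M$ is positive.

\subsection{The scale of the excess mass}

For a parameter $\gamma\in(0,1)$ define
\begin{equation}\label{defL}
L(t)=\inf\Big\{r\exp\Big(\frac1{\gamma\eps^{3/4}}\Big)\ :\ x\in\RR^2,\ r>0,\ \eps=m(t,x,r)-8\pi>0\Big\}\,.
\end{equation}
This function is finite, upper semicontinuous, and has a positive lower bound on compact subintervals of $[0,t^*)$. The following lemma, proved in Appendix \ref{app:B}, shows that low free energy forces $L$ to be small.

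\begin{lemma}\label{lem:HLS}
There is $C_2=C_2(M,\gamma)$ such that $\cF(t)\ge c_M\log L(t)-C_2$.
\end{lemma}

The main step of the paper is a statement in the opposite direction.

\begin{proposition}[Dissipation or further concentration]\label{prop:main}
Let $\eta_0\in(0,1)$. There is $\gamma=\gamma(\eta_0,M,C_0,c_0)$ such that the following holds. Assume
\[
L(t_0)\le\lambda\,,\qquad t_0+2\lambda<t^*\,,\qquad\sup_xm(t_0,x,\lambda)\le16\pi-\eta_0\,.
\]
Then there is $\tau\in(0,\lambda]$ such that, with $I=[t_0,t_0+2\tau]$,
\begin{equation}\label{alt}
\int_ID\ge\frac{\tau}{\lambda+\lambda^2}\qquad\text{or}\qquad\Big|\Big\{t\in I:L(t)\le\frac\lambda{100}\Big\}\Big|\ge\frac\tau4\,.
\end{equation}
\end{proposition}

\begin{proof}
\emph{Step 1: choice of the scales.} We may take $t_0=0$. After a translation there is a ball $B(0,r)$ such that
\[
m(0,0,r)=8\pi+\eps\,,\qquad q:=\gamma\eps^{3/4}>0\,,\qquad re^{1/q}\le2L(0)\le2\lambda\,.
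\]
Since $q\le\gamma M^{3/4}$, we can make $q$ as small as we wish by the choice of $\gamma$. Set
\[
\tau=q^{-4}r\,,\qquad R=q^{-8}r\,,\qquad\nu=\eps q|\log q|\,,\qquad h_j=q^{b+j}\min(\tau,1)\,.
\]
The exponent $b\ge1$ is fixed in Step 5 and depends only on $M,C_0,c_0$. The constants $C$ below do not depend on $b$ or $\gamma$, and $\gamma$ is chosen last. As $r\le2e^{-1/q}\lambda$ and $\eps\ge q^{4/3}$, we have for small $q$
\begin{equation}\label{sizes}
R\le\lambda\,,\qquad\tau\le q^{b+30}\lambda\,,\qquad\max(q^4,q^4/\eps)\le\nu\,,\qquad\nu\eps^{-1/2}\le\eps\,q^{1/3}|\log q|\,.
\end{equation}

Write $m(0,0,R)=8\pi+\eps'$ and $q'=\gamma(\eps')^{3/4}$. By definition of $L$ we have $Re^{1/q'}\ge\frac12re^{1/q}$. Hence $1/q'\ge1/q-9|\log q|$, which gives $\eps'-\eps\le C\nu$. Thus $B(0,R)\setminus B(0,r)$ initially has mass at most $C\nu$. Let $B_0=B(0,2\tau)$. By \eqref{speed}, for $0\le t\le3\tau/2$,
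\begin{equation}\label{masses}
\int_{B_0}\rho\ge8\pi+\eps\,,\qquad\int_{B(0,R/2)\setminus B_0}\rho\le C\nu\,,\qquad\int_{B(0,R/2)}\rho\le16\pi-\eta_0\,.
\end{equation}
Let $\delta=\int_0^{2\tau}D$. By \eqref{sizes} we have $h_{30}/\tau\ge q^{b+30}/(1+\lambda)\ge\tau/(\lambda+\lambda^2)$. So the first alternative in \eqref{alt} holds unless
\begin{equation}\label{small}
\delta\le h_{30}/\tau\le q^{30}\,,
\end{equation}
which we assume from now on. Fix a smooth cut-off $0\le\zeta\le1$, equal to $1$ on $B(0,4\tau)$ and supported in $B(0,5\tau)$, with $|\nabla^k\zeta|\le C\tau^{-k}$ for $k=1,2$.

\medskip\noindent
\emph{Step 2: a thin core stays thin.} Let $K_1=K(\eta_0/4)$ be given by Lemma \ref{lem:core}, and set
\[
\eta=\min\big(\eta_0/4,\,10^{-4},\,1/(3K_1)\big)\,,\qquad K=K(\eta)\,.
\]
By \eqref{small}, part (i) of that lemma applies, with either pair of constants, at every point where $t\le5\tau/4$ and $\ell(t,x)\le2h_9$. Let $l(t)$ be the minimum of $\ell(t,x)$ over $|x|\le5\tau$, attained at $x(t)$. If $l(t)\le h_9$, then $B(x(t),h_9)$ has mass at least $m_0$, so it meets $B_0$ by \eqref{masses}. Hence $B(x(t),Kh_9)\subset B(0,4\tau)$, and parts (ii) and (iii) apply at $(t,x(t))$.

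We claim that
\begin{equation}\label{dich}
\text{either}\quad l\ge h_{11}\ \text{ on }[0,\tau]\,,\qquad\text{or}\quad l\le h_9\ \text{ on }[0,\tau]\,.
\end{equation}
Let $\Lambda=h_{10}^{-2}$, $\beta(s)=\Lambda s/(\Lambda+s)$ and $Y(t)=\iint\zeta\beta(f)\,dvdx$. We have
\[
f'\,|\beta'(f)-\beta'(f')|\le\frac{2\Lambda|f-f'|}{\Lambda+f}\le2\big(\sqrt f-\sqrt{f'}\big)^2+4\sqrt{\beta(f)}\,\big|\sqrt f-\sqrt{f'}\big|\,.
\]
Since $\beta(f)\le\min(\Lambda,f)$, the convolution of $\int\beta(f)\,dv$ with $|x|^{-1}$ is at most $C\sqrt\Lambda$. Hence $\iint(1+|E|)\beta(f)\le C/h_{10}$. By \eqref{chain}, \eqref{masses} and \eqref{small}, the oscillation of $Y$ on $[0,3\tau/2]$ is at most
\[
C\big(\nu+\delta+\sqrt{\delta\tau/h_{10}}\big)\le C(\nu+q^{10})\,.
\]
If \eqref{dich} fails, the continuous function $l$ takes both values $h_9$ and $h_{11}$. Apply Lemma \ref{lem:core}(ii) at the corresponding times. At some time a mass $8\pi-\eta$ satisfies $f\le Kq^2\Lambda$, so that $Y\ge(1-Kq^2)(8\pi-\eta)$. At another time a mass $8\pi-\eta$ satisfies $\beta(f)\le\Lambda\le Kq^2f$, so that $Y\le16\pi-\eta_0-(1-Kq^2)(8\pi-\eta)$. For small $q$ these two values of $Y$ differ by at least $\eta_0/4$. This contradiction proves \eqref{dich}.

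\medskip\noindent
\emph{Step 3: a localized virial inequality.} For $\kappa\in(0,1)$ let $w(v)=1/\max(|v|^2,\kappa)$. Then
\[
|v|^2w\le1\,,\qquad|v|w\le\kappa^{-1/2}\,,\qquad\int_Vv\otimes v\,w\,dv=\theta\,\mathrm{Id}\quad\text{with}\quad2\theta=1-\kappa/2\,.
\]
Consider a bounded function $\Psi(t,x,v)$ on $[0,\tau]\times\RR^2\times V$, Lipschitz in $(t,x)$, with the following properties:
\begin{itemize}
\item $\Psi$ vanishes unless $|x|\le5\tau$ and $\ell(t,x)\ge h_{11}$;
\item $\Psi(\tau)\ge0$, $\X\Psi\le C\tau$, and $|\Psi(0,x,v)|\le C\nu\tau^2$ for $|x|\le r$;
\item $\int v\Psi\,dv=\theta(\tau-t)\Phi(t,x)$, where $\Phi$ is $C$-Lipschitz in $x$.
\end{itemize}
We test the equation $\X f=(v\cdot E)\rho+\cE$ against $\Psi$. By \eqref{approx}, Lemma \ref{lem:inter} and \eqref{small}, the term with $\cE$ is at most $C\|\Psi\|_\infty\sqrt{\delta\tau/h_{11}}\le C\nu\|\Psi\|_\infty$. The term at $t=0$ is at most $C\nu(\tau^2+\|\Psi\|_\infty)$. For the force term we use \eqref{sym}. Pairs with a point in $B(0,R/2)\setminus B_0$ contribute $O(\nu)$ to \eqref{sym}, and pairs with a point outside $B(0,R/2)$ contribute $O(\tau/R)=O(\nu)$. Altogether,
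\begin{equation}\label{virial}
\int_0^\tau\Big[\frac{\theta(\tau-t)}{4\pi}\iint_{B_0\times B_0}k_\Phi\,\rho(x)\rho(y)-\iint_{B_0\times V}f\,\X\Psi\Big]dt\le C\nu\big(\tau^2+\|\Psi\|_\infty\big)\,.
\end{equation}

\medskip\noindent
\emph{Step 4: the first case of \eqref{dich} is impossible.} Assume $l\ge h_{11}$ on $[0,\tau]$. Take $\kappa=\eps/M$ and
\[
\psi=\tfrac12|x|^2\zeta\,,\qquad\tilde\psi(t,x,v)=\min_{|y-x|\le|v|(\tau-t)}\psi(y)\,,\qquad\Psi=w\,\big[\psi-\tilde\psi+(\tau-t)\,v\cdot\nabla\psi\big]\,.
\]
The term $\tilde\psi$ serves to keep $\Psi$ small for slow cells. It is even in $v$, it satisfies $0\le\tilde\psi\le\psi$, and it is nondecreasing along characteristics. Hence $\Phi=\nabla\psi$, $\Psi(\tau)=0$, and
\[
\X\Psi\le(\tau-t)\,w\,\nabla^2\psi(v,v)\,,\qquad|\Psi|\le C\tau^2|v|w\le C\tau^2\eps^{-1/2}\,.
\]
For $|x|\le r$ we have $|\Psi|\le Cr\tau/\eps\le C\nu\tau^2$ by \eqref{sizes}. So \eqref{virial} applies. On $B_0$ we have $\X\Psi\le\tau-t$ and $k_\Phi=1$. Let $m=\int_{B_0}\rho$. Then $2\theta m\ge m-\eps/2\ge8\pi+\eps/2$, and the bracket in \eqref{virial} is at least
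\[
(\tau-t)\,m\Big(\frac{2\theta m}{8\pi}-1\Big)\ge\frac\eps2(\tau-t)\,.
\]
We obtain $\eps\le C\nu\eps^{-1/2}$, which contradicts \eqref{sizes} for small $q$.

\medskip\noindent
\emph{Step 5: a thin core absorbs the excess mass.} We now know that $l\le h_9$ on $[0,\tau]$. We first follow the core. Set $s_0=0$ and $s_{k+1}=s_k+l(s_k)/4$, until $\tau$ is passed, which takes finitely many steps. At time $s_{k+1}$ each of the balls
\[
B\big(x(s_k),(K_1+\tfrac14)\,l(s_k)\big)\,,\qquad B\big(x(s_{k+1}),\tfrac54K_1\,l(s_k)\big)
\]
has mass at least $8\pi-\eta_0/4$. By \eqref{masses} they intersect, so $|x(s_{k+1})-x(s_k)|\le l(s_k)/\eta$. Lemma \ref{lem:core}(iii) improves this to $|x(s_{k+1})-x(s_k)|\le\eta\,l(s_k)$.

Let $a(t)$ be the piecewise affine curve with $a(s_k)=x(s_k)$. Then $|\dot a|\le4\eta$. The ball $B(a(0),h_9)$ meets $B(0,r)$, so $|a(0)|\le2r$. The ball $B_c(t)=B(a(t),(K+1)h_9)$ is contained in $B_0$ and has mass at least $8\pi-\eta$. If $|x|\le5\tau$ and $\ell(t,x)<h_{11}$, then $B(x,Kh_{11})$ also has mass at least $8\pi-\eta$, so it meets $B_c(t)$. Consequently
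\begin{equation}\label{outside}
\ell(t,x)\ge h_{11}\qquad\text{if }\ |x|\le5\tau\ \text{ and }\ |x-a(t)|\ge h_8\,.
\end{equation}

Next we choose a test function which vanishes on the core. Let $g(s)=\min\big(1,(\sqrt{s/h_0}-q^4)_+\big)$. Then $g=0$ for $s\le h_8$, $g=1$ for $s\ge2h_0$, and $0\le sg'\le\frac12(g+q^4)$. Take $\kappa=1/10$, write $z=x-a(t)$, and set
\[
\psi(z)=\int_0^{|z|}sg(s)\,ds\,,\qquad\phi=\nabla\psi=z\,g(|z|)\,,\qquad\Psi=\zeta(x)\,w\,\big[\psi+(\tau-t)(v\cdot\phi+4\eta|\phi|)\big]\,.
\]
The matrix $\nabla\phi$ is symmetric, with eigenvalues in $[0,\frac32g+q^4]$. We have $\Phi=\zeta\phi$, $\|\Psi\|_\infty\le C\tau^2$, and $|\Psi(0)|\le Cr\tau$ for $|x|\le r$. By \eqref{outside}, $\Psi$ is admissible in \eqref{virial}. On $B_0$,
\begin{align*}
\X\Psi&=w\big[-\dot a\cdot\phi-4\eta|\phi|+(\tau-t)\,(v-\dot a)\cdot\nabla_z(v\cdot\phi+4\eta|\phi|)\big]\\
&\le(\tau-t)\,w\,(|v|+4\eta)^2\big(\tfrac32g+q^4\big)\le(\tau-t)\,(1.6\,g+2q^4)\,.
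\end{align*}
Since $\psi$ is convex, $k_\Phi\ge0$ on $B_0\times B_0$. If $y\in B_c(t)$, $x\in B_0$ and $g(|z|)>0$, then $\Phi(y)=0$ and $|y-a|\le(K+1)q|z|$. For such pairs $k_\Phi(x,y)\ge(1-CKq)g(|z|)$. Let $N(t)=\int_{B_0}g(|z|)\rho\,dx$. Counting these pairs in both orders and using $2\theta=0.95$, we get
\[
\frac\theta{4\pi}\iint_{B_0\times B_0}k_\Phi\,\rho(x)\rho(y)\ge\frac{2\theta(8\pi-\eta)}{4\pi}(1-CKq)\,N\ge1.8\,N\,.
\]
Thus \eqref{virial} yields $\int_0^\tau(\tau-t)N\,dt\le C\nu\tau^2$. Hence $N(t)\le C_1\nu$ on a subset of $[0,\tau/2]$ of measure at least $\tau/4$, where $C_1=C_1(M,C_0,c_0)$. At these times
\[
m(t,a(t),2h_0)\ge8\pi+\eps\big(1-C_1q|\log q|\big)\,.
\]
By \eqref{defL}, for small $q$,
\[
L(t)\le2h_0\exp\big(1/q+C_1|\log q|\big)\le2q^{\,b-4-C_1}\,re^{1/q}\le4q^{\,b-4-C_1}\lambda\,.
\]
We choose $b=C_1+5$, and then $\gamma$ small enough. This gives the second alternative in \eqref{alt}.
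\end{proof}

\subsection{Blow-up in finite time}

\begin{proof}[Proof of Theorem \ref{thm:BU}, cases (a) and (b)]
We may assume $\eta_0<1$. In case (a) we choose $\eta_0\le16\pi-M$. Let $\gamma$ be given by Proposition \ref{prop:main}.

Fix $t_0<t_1$ and $\lambda>0$. Suppose that $t_1+3\lambda<t^*$ and that $\sup_xm(t,x,\lambda)\le16\pi-\eta_0$ on $[t_0,t_1+3\lambda]$. Let $A(\lambda,t_1)$ be the measure of $\{t\in[t_0,t_1]:L(t)\le\lambda\}$. Each point of this set is the left endpoint of an interval satisfying \eqref{alt}. By Vitali's covering lemma there is a disjoint family of such intervals, of lengths $2\tau_i$, with $A(\lambda,t_1)\le10\sum\tau_i$. Therefore
\[
A(\lambda,t_1)\le10(\lambda+\lambda^2)\int_{t_0}^{t_1+2\lambda}D+40\,A\big(\lambda/100,\,t_1+2\lambda\big)\,.
\]
We iterate this inequality. The last term vanishes after finitely many steps, because $L$ has a positive lower bound on $[t_0,t_1+3\lambda]$. We find
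\begin{equation}\label{cover}
A(\lambda,t_1)\le20(\lambda+\lambda^2)\int_{t_0}^{t_1+3\lambda}D\,.
\end{equation}

Now define
\[
\lambda_k=\exp\frac{\cF(f_0)+C_2-k}{c_M}\,,\qquad s_0=0\,,\qquad s_{k+1}=s_k+23(\lambda_k+\lambda_k^2)\,.
\]
The sequence $s_k$ converges to some $s_\infty\le C(\lambda_0+\lambda_0^2)$. Suppose that $s_\infty<t^*$. The bound $m(t,x,\lambda_0)\le16\pi-\eta_0$ holds on $[0,s_\infty]$. This is trivial in case (a). In case (b) it follows from \eqref{speed}, once $\cF(f_0)$ is so negative that $\lambda_0\le1$ and $s_\infty\le1$.

If $\cF(s_k)\le\cF(f_0)-k$, then $L\le\lambda_k$ at all later times, by Lemmas \ref{lem:F} and \ref{lem:HLS}. Applying \eqref{cover} with $t_0=s_k$ and $t_1=s_k+20(\lambda_k+\lambda_k^2)$, we get $\int_{s_k}^{s_{k+1}}D\ge1$. By induction, $\cF(s_k)\le\cF(f_0)-k$ for all $k$. This is impossible since $\cF(s_\infty)$ is finite. Hence $t^*\le s_\infty$.
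\end{proof}

\subsection{Blow-up for arbitrary supercritical mass}

\begin{proof}[End of the proof of Theorem \ref{thm:BU}]
Let $M>8\pi$, and take $\gamma=1/2$. Suppose that there is no blow-up. Then $t^*=\infty$ and $\ell\ge r_1$ for some $r_1\in(0,1]$. In particular $L\ge r_1$. Lemmas \ref{lem:F} and \ref{lem:HLS} show that $\int_0^\infty D<\infty$, and that $L$ is bounded above.

By \eqref{defL} there are therefore $c,r_2>0$ and points $x_n$ such that $m(n,x_n,r_2)\ge8\pi+c$ for every integer $n$. Lemma \ref{lem:rigid} in Appendix \ref{app:A} applies to $r_1^2f(n+r_1t,x_n+r_1x,v)$. The limit it provides has mass at least $8\pi+c$. This is a contradiction, since that limit has mass $0$ or $8\pi$.
\end{proof}

\section{Global existence up to the critical mass}\label{sec:GE}

We use the logarithmic Hardy-Littlewood-Sobolev inequality \cite{CL,Be}. For a density $\rho$ of mass $m$, with finite entropy and finite logarithmic moment, it reads
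\begin{equation}\label{logHLS}
\int\rho\log\rho+\frac2m\iint\log|x-y|\,\rho(x)\rho(y)\ge m\,(\log m-1-\log\pi)\,.
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:GE}]
Assume $t^*<\infty$. Since $|j|\le\rho$, the family $\rho(t)$ is tight and converges narrowly to a measure $\rho^*$. By Proposition \ref{prop:reg} we have $\ell(t_n,x_n)\to0$ along a sequence with $t_n\to t^*$. The points $x_n$ are bounded by tightness. So $\rho^*$ has an atom of mass at least $m_0$ at some point $x^*$, and \eqref{speed} gives $\ell(t,x^*)\le t^*-t$.

If $\int_0^{t^*}D<\infty$, then Lemma \ref{lem:core}(i) applies at $(t,x^*)$ for $t$ close to $t^*$. It gives $m(t,x^*,K(t^*-t))\ge8\pi-\eta$. As $\eta$ is arbitrary, the atom has mass at least $8\pi$.

If $\int_0^{t^*}D=\infty$, then $\cF(t)\to-\infty$. This forces $M>8\pi$. Indeed, for $M\le8\pi$, Jensen's inequality and \eqref{logHLS} give $\cF\ge(1-\frac M{8\pi})\int\rho\log\rho-C$, and the entropy is bounded below on $[0,t^*)$ because the logarithmic moment is bounded. Lemma \ref{lem:HLS} now shows that $L(t)\to0$. So there are balls of vanishing radius with mass above $8\pi$, and again $\rho^*$ has an atom of mass at least $8\pi$.

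Finally suppose that $\rho^*=M\delta_{y}$. By \eqref{speed}, $\rho(t)$ is supported in $\overline B(y,t^*-t)$. The turning rate is bounded on $[0,t]$ for each $t<t^*$, so $f(t,x+tv,v)>0$ whenever $f_0(x,v)>0$. Letting $t\to t^*$, we get $x+t^*v=y$ almost everywhere on $\{f_0>0\}$. This is impossible, because that relation defines a null set.
\end{proof}

\appendix

\section{Solutions with vanishing dissipation}\label{app:A}

For $0<r\le1$, the function $r^2f(t_0+rt,x_0+rx,v)$ solves \eqref{model} with the kernel $rT(p/r,v,v')$. This kernel satisfies \ref{A2} with the same constants. The mass and the time integral of $D$ are unchanged.

The dissipation gives no information where $E=0$, and rescaled solutions need not be bounded. We overcome this with the help of two known results.
\begin{itemize}
\item If $u\in L^1_\loc(\RR^2)$ and $\Delta u$ is a locally finite measure, then the absolutely continuous part of $\Delta u$ vanishes almost everywhere on $\{\nabla u=0\}$ \cite{APR}.
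\item If $u\in L^1_\loc(\RR^2)$ and $-\Delta u=e^u\in L^1(\RR^2)$, then $u$ is smooth \cite{BM}, and by \cite{ChL}
\begin{equation}\label{bubble}
e^{u(x)}=\frac{8\alpha^2}{(\alpha^2+|x-x_1|^2)^2}\qquad\text{for some }\alpha>0,\ x_1\in\RR^2\,.
\end{equation}
This function has mass $8\pi$.
\end{itemize}

\begin{lemma}\label{lem:rigid}
Let $f_n$ be solutions of mass $M$ on $I=[0,1/4]$, for kernels satisfying \ref{A2} with the same constants. Assume that $\int_ID_n\to0$ and that $\ell_n(0,x)\ge1/2$ for $|x|<n$. Then, along a subsequence, $f_n\rightharpoonup U$ weakly in $L^1_\loc(I\times\RR^2\times V)$, and $\rho_n(t)\to U$ vaguely for every $t\in I$. Here $U=U(x)$ is either zero or of the form \eqref{bubble}.
\end{lemma}

\begin{proof}
We pass to subsequences freely. Since $|j_n|\le\rho_n$, the measures $\rho_n(t)$ converge vaguely, for every $t$, to a vaguely continuous family $\rho(t)$. By \eqref{speed} its mass $m$ does not depend on $t$. The fields $E_n$ converge in $L^1_\loc(I\times\RR^2)$ to the field $E$ of $\rho$. By Lemma \ref{lem:inter}, $\rho_n|E_n|$ is bounded in $L^1_\loc$. Hence $\cR_n,\cE_n\to0$ in $L^1_\loc$, and $\rho_nE_n$ converges vaguely to a vector measure $G$.

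\medskip\noindent
\emph{Step 1: the equi-integrable part.} By the biting lemma there are sets $A_n\subset I\times\RR^2$, with $|A_n|\to0$, such that $\rho_n\one_{A_n^c}$ is equi-integrable. Let $U(t,x)$ be its weak limit in $L^1_\loc$. Then $U\le\rho$ and $U|E|\in L^1_\loc$. By \cite{APR}, $U=0$ almost everywhere on $\{E=0\}$.

Fix $\kappa>0$ and work on a bounded set. On $\{|E_n|\ge\kappa\}$ we have $f_n-\rho_n\to0$ in $L^1$, by \eqref{iso}. The mass of $\{|E_n|<\kappa\}\setminus A_n$ is asymptotically at most $\int_{\{|E|\le2\kappa\}}U$, which tends to $0$ with $\kappa$. Thus $(f_n-\rho_n)\one_{A_n^c}\to0$ in $L^1_\loc$. It follows that $f_n\one_{A_n^c}$ is locally equi-integrable and converges weakly to $U$.

With $\beta(s)=\Lambda s/(\Lambda+s)$, equation \eqref{approx} gives
\[
\X\beta(f_n)=f_n\beta'(f_n)\,v\cdot E_n+\beta'(f_n)\cR_n\,.
\]
The functions $\beta(f_n)$ and $f_n\beta'(f_n)$ are bounded, so we can let $n\to\infty$. By equi-integrability off $A_n$, both weak limits increase to $U$ as $\Lambda\to\infty$. We obtain $\X U=U\,v\cdot E$. As $U$ does not depend on $v$, this means
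\begin{equation}\label{U}
\partial_tU=0\,,\qquad\nabla U=UE\,.
\end{equation}

\medskip\noindent
\emph{Step 2: the concentrated part feels no force.} Let $\mu$ be the vague limit of $f_n\one_{A_n}$. By \eqref{approx} and \eqref{U},
\begin{equation}\label{mu}
\X\mu=v\cdot(G-\nabla U)\,.
\end{equation}
Split $f_n=f_n^0+f_n^1$, where $f_n^0$ solves the equation with the loss term only and with initial value $f_n(0)$. By Duhamel's formula, $\int f_n^1\,dv$ is bounded by the convolution in $(t,x)$ of $C(1+|E_n|)\rho_n$ with $t^{-2}\one_{\{|x|<t<1\}}$. This kernel belongs to $L^{5/4}$. So $\int f_n^1\,dv$ is bounded in $L^{5/4}_\loc$, and $f_n^1\one_{A_n}\to0$ in $L^1_\loc$. Now
\[
\big|(f_n^0-\Lambda)_+-f_n\one_{A_n}\big|\le(\Lambda+f_n^1)\one_{A_n}+(f_n-\Lambda)_+\one_{A_n^c}\,.
\]
The right-hand side tends to $0$ in $L^1_\loc$ as $n\to\infty$ and then $\Lambda\to\infty$. Since $\X(f_n^0-\Lambda)_+\le0$, we deduce $\X\mu\le0$. But the right-hand side of \eqref{mu} is odd in $v$. Therefore $G=\nabla U$.

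Test this identity against $\Phi=x\,\zeta_0(x/R)$, where $\zeta_0$ is a cut-off equal to $1$ on $B(0,1)$, and use \eqref{sym} for $\rho_n$. The function $k_\Phi$ is bounded independently of $R$. It equals $1$ on $B(0,R)^2$, and it tends to $0$ when either point goes to infinity. Letting $n\to\infty$ and then $R\to\infty$, we find
\begin{equation}\label{poho}
m^2=8\pi\int U\,dx\,.
\end{equation}

\medskip\noindent
\emph{Step 3: there is no concentrated part.} If $U=0$, then $m=0$ and we are done. Otherwise fix a time at which $U\le\rho(t)$ and $\nabla U=UE(t)\in L^1_\loc$. Let $S\in W^{1,1}_\loc$ be a potential of $E(t)$. The function $Ue^{-S}$ is constant on almost every horizontal and vertical line. Adding a constant to $S$, we thus have $U=e^S$.

We adapt the isoperimetric argument of Ding, presented in \cite{ChL}. Let $u$ be a mollification of $S$. By Jensen's inequality $-\Delta u=e^u+h$ with $h\ge0$, and $\int(e^u+h)=m$. The function $u$ is Lipschitz and $e^u$ is integrable, so $u\to-\infty$ at infinity. Its level sets are null, because $\Delta u<0$. Let $P(s)=\int_{\{u>s\}}(e^u+h)$. By symmetry,
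\[
\frac{m^2}2=\int(e^u+h)\,P(u)\,dx\,,\qquad\int h\,P(u)\,dx\ge\frac12\Big(\int h\Big)^2.
\]
For a regular value $s$ we have $P(s)=\int_{\{u=s\}}|\nabla u|$. The Cauchy-Schwarz and isoperimetric inequalities give $P(s)\int_{\{u=s\}}|\nabla u|^{-1}\ge4\pi|\{u>s\}|$. By the coarea formula, $\int e^uP(u)\,dx\ge4\pi\int e^u$. When the mollification is removed, $\int e^u\to\int U$ by Fatou's lemma and Jensen's inequality. Hence
\[
m^2\ge8\pi\int U+\Big(m-\int U\Big)^2.
\]
Comparing with \eqref{poho}, we get $m=\int U$. Thus $\mu=0$, and $\rho(t)=U$ for almost every $t$, hence for every $t$. Finally $-\Delta S=e^S$, so $U$ has the form \eqref{bubble}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:core}]
Each assertion becomes weaker when $K$ increases, so we may treat them separately. For (i), assume at first that $\ell(t,\cdot)\ge l/2$ on $B(x,K l)$.

If an assertion fails for every $K=n$, rescale the counterexamples so that $t=0$, $x=0$ and $l=1$, and apply Lemma \ref{lem:rigid}. Since $m_n(0,0,1)=m_0$, the limit $U$ has the form \eqref{bubble}. As $U$ has mass $8\pi$, (i) holds for large $n$. So does (ii), because $f_n$ is locally equi-integrable.

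For (iii), note that $U>0$. Hence $\ell_n(t,\cdot)$ converges locally uniformly, for each $t\in I$, to the concentration radius of $U$. The latter has its only minimum at $x_1$. Since $0$ minimizes $\ell_n(0,\cdot)$ on $B(0,n)$, we have $x_1=0$, and (iii) holds for large $n$. In each case we have reached a contradiction.

It remains to remove the extra assumption in (i). If it fails at $x$, move to a point of $B(x,Kl)$ where $\ell(t,\cdot)<l/2$, and repeat. Since $\ell(t,\cdot)$ has a positive lower bound, this stops at a point of $B(x,2Kl)$ where the assumption holds. Hence $m(t,x,3Kl)\ge8\pi-\eta$, and we replace $K$ by $3K$.
\end{proof}

\section{A lower bound for the free energy}\label{app:B}

\begin{proof}[Proof of Lemma \ref{lem:HLS}]
In this proof constants depend on $M$ and $\gamma$. By Jensen's inequality,
\[
\cF\ge H(\rho):=\int\rho\log\rho+\frac1{4\pi}\iint\log|x-y|\,\rho(x)\rho(y)\,.
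\]
For a density of mass $m$ we have $H(\rho)=H(\lambda^2\rho(\lambda\,\cdot))+c_m\log\lambda$, where $c_m=m^2/(4\pi)-2m$. We may therefore assume $L=1$, and must prove $H(\rho)\ge-C$. By \eqref{defL},
\begin{equation}\label{dini}
\int_{B(x,r)}\rho\le8\pi+\omega(r)\,,\qquad\omega(r)=(\gamma|\log r|)^{-4/3}\,,\qquad0<r<1\,.
\end{equation}

A randomly translated square grid of side $d$ separates $x$ from $y$ with probability at most $2|x-y|/d$. So for any density $\varrho\le\rho$ and any $d$, some grid of side $d$ satisfies
\begin{equation}\label{grid}
\iint_{\{x,y\text{ in different squares}\}}\log_+\frac d{|x-y|}\,\varrho(x)\varrho(y)\le M^2\,.
\end{equation}

\medskip\noindent
\emph{Step 1: pieces of bounded diameter.} Let $0\le\varrho\le\rho$ have mass $m\le16\pi$ and support of diameter at most $1$. We claim that
\begin{equation}\label{piece}
H(\varrho)\ge m\log m-Cm\,.
\end{equation}
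For $m\le8\pi$ this follows from \eqref{logHLS}, since $\log|x-y|\le0$. It does not require \eqref{dini}.

Let $m>8\pi$. Let $r_0\le1$ be the smallest radius of a ball of $\varrho$-mass $8\pi$, and place the origin at the centre of this ball. Take a grid of side $r_0/2$ satisfying \eqref{grid}. Each square has mass at most $8\pi$. Let $\Omega\subset B(0,3r_0)$ be the union of the squares which meet $B(0,2r_0)$. Set $\varrho_1=\varrho\one_\Omega$ and $\varrho_2=\varrho-\varrho_1$. Their masses satisfy $m_1\ge8\pi\ge m_2$, and so $H(\varrho_2)\ge-C$.

Dilate $\varrho_1$ by the factor $1/r_0$, and apply the case already proved to each of its squares, whose number is bounded. With \eqref{grid} this gives $H(\varrho_1)\ge-C-c_{m_1}|\log r_0|$. By \eqref{dini}, $(m_1-8\pi)|\log r_0|\le C$. Hence $H(\varrho_1)\ge-C$.

For $x\in\Omega$ and $y\notin\Omega$ we have
\[
\log|x-y|\ge\log\frac{|y|}7-\log_+\frac{r_0}{2|x-y|}\,.
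\]
Moreover, by \eqref{dini},
\[
\int\varrho_2\log_+\frac1{|y|}\,dy=\int_0^1\Big(\int_{B(0,r)}\varrho_2\Big)\frac{dr}r\le\int_0^1\min(\omega(r),8\pi)\,\frac{dr}r<\infty\,.
\]
By \eqref{grid}, the interaction between $\varrho_1$ and $\varrho_2$ is therefore bounded below. This proves \eqref{piece}.

\medskip\noindent
\emph{Step 2: summation.} Choose $d\le1/2$ with $\omega(d)\le8\pi$, and a grid of side $d$ satisfying \eqref{grid} for $\rho$. Each square $Q$ has mass $m_Q\le16\pi$. By \eqref{piece} and \eqref{grid},
\[
H(\rho)\ge\sum_Qm_Q\log m_Q+\frac1{4\pi}\iint\log(1+|x-y|)\,\rho(x)\rho(y)-C\,.
\]
Since $M/(4\pi)>2$, the sum $\sum_Q(1+\operatorname{dist}(y,Q))^{-M/(4\pi)}$ is bounded uniformly in $y$. Jensen's inequality then gives
\[
\sum_Qm_Q\log m_Q+\frac M{4\pi}\int\log(1+|x-y|)\,\rho(x)\,dx\ge-C\qquad\text{for every }y\,.
\]
Integrating against $\rho(y)\,dy/M$, we conclude that $H(\rho)\ge-C$.
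\end{proof}

\end{document}
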